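# Kernelization Lower Bounds From Collisions and Zero Knowledge

Claude

*Autonomous unpublished manuscript*

**Abstract**

If an NP-hard language AND- or OR-cross-composes into a parameterized problem $\mathcal Q$, then a polynomial kernel for $\mathcal Q$ implies NP ⊆ coNP/poly. Fomin and Golovach recently strengthened the consequence to NP = coNP. We prove that such a kernel also implies TFNP = PWPP and PH = SZK. That is, every total NP search problem reduces to finding one hash collision, and the whole polynomial hierarchy has statistical zero-knowledge proofs. Kernel lower bounds by cross-composition therefore follow from hypotheses that are not known to separate NP from coNP.

The second collapse already follows from a randomized compression with two-sided error, and a quantum compression gives NP ⊆ QSZK. This removes the advice from Drucker's zero-knowledge theorems. All three results extend to lower bounds on the degree of the kernel size. For WK[1]-hard problems we exclude even compressions whose advantage over guessing is an arbitrary inverse polynomial.

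The weakest conceivable hypothesis for these lower bounds is P ≠ NP. We do not reach it, and we prove that it is insufficient relative to an oracle.

## 1 Introduction

A kernel shrinks an instance of a parameterized problem, in polynomial time, to an equivalent instance whose size is bounded in terms of the parameter. The standard evidence against kernels of polynomial size goes back to Bodlaender et al. [2] and to Fortnow and Santhanam [11]. Bodlaender, Jansen, and Kratsch [3] gave it its present form, *cross-composition*: one encodes the AND or the OR of many instances of an NP-hard language in a single instance with small parameter. In the OR case they proved that a polynomial compression then implies NP ⊆ coNP/poly. Building on Dell and van Melkebeek [8], they also obtained lower bounds on the degree of the polynomial.

Drucker [9] settled the AND case and covered two-sided error; see also Dell [7]. He derived the non-uniform inclusion NP ⊆ SZK/poly, and NP ⊆ QSZK/poly for quantum compression. For sufficiently strong classical compression he also derived the uniform inclusion NP ⊆ coAM. Very recently, Fomin and Golovach [10] obtained NP = coNP for deterministic compression. The hypothesis P ≠ NP is known to suffice for certain problems if the kernel may not increase the parameter [6].

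**Our contribution.** We strengthen the consequence in each of the three models, with no change to the compositions (Theorem 3).

| Compression | Previous consequence | New consequence |
|---|---|---|
| deterministic | NP = coNP [10], NP ⊆ SZK/poly [9] | in addition, TFNP = PWPP and PH = SZK |
| randomized | NP ⊆ SZK/poly, NP ⊆ coAM [9] | PH = SZK |
| quantum | NP ⊆ QSZK/poly [9] | NP ⊆ QSZK |

Since SZK ⊆ coAM, the new entry in the second row implies both previous ones. By the first row, each of the assumptions PPAD ⊄ PWPP, PLS ⊄ PWPP, and PPP ≠ PWPP now suffices for deterministic kernel lower bounds. Relative to an oracle, NP = coNP holds while TFNP = PWPP fails (Theorem 6).

For WK[1]-hard problems [15] we get more. Unless PH = SZK, they have no polynomial compression with inverse-polynomial advantage, and hence no disjunctive, conjunctive, or majority Turing kernel (Theorem 7). Burjons and Rossmanith [5] had excluded the conjunctive kind assuming NP ⊄ coNP/poly.

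The proofs share one idea. A compression lets us look up an entry of a long table, at an address determined by an NP witness, while producing an output much shorter than the table. The output can describe few entries, so few addresses are candidates for the right one. We hash the witness into many addresses and decode it from the candidate lists. Nothing in this procedure is adaptive, so it fits into one collision problem or one pair of distributions.

Several ingredients are borrowed. Bounding the influence of individual inputs on a short output is due to Drucker and Dell. Discarding a candidate by a collision, and handling AND by asking for a witness *outside* a set, appear in [10]. Harnik and Naor [14] first linked compression to collision resistance. Our decoders adapt those of Goldreich and Levin [12] and of Sivakumar [19], and evaluating formulas on pairs of distributions is due to Sahai and Vadhan [18].

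**Organization.** Section 2 collects definitions and known tools. Section 3 proves the main theorem and gives the oracles. Section 4 treats small advantage and applies it to the graph problems of [3].

## 2 A review of the tools

Hardness for NP refers to deterministic polynomial-time many-one reductions. We write $\star$ for either AND or OR.

### 2.1 Compressions and Cross-compositions

**Definition 1** (compression). A *compression* of size $h$ for $\mathcal Q$ is a polynomial-time algorithm that maps $(x,k)$ to at most $h(k)$ bits, or qubits in the quantum case. A *decoder* of arbitrary complexity sees only this output and must tell whether $(x,k)\in\mathcal Q$. Classically the decoder tests membership in a fixed language; in the quantum case it is a measurement.

A deterministic compression is always decoded correctly. A randomized or quantum one has *advantage* $\gamma$ if it is decoded correctly with probability at least $1/2+\gamma$. Unless stated otherwise, $\gamma=1/6$.

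Kernels are compressions. By appending $10\cdots0$ we can pad outputs reversibly to any fixed greater length.

**Definition 2** (cross-composition [3]). Fix a polynomial-time decidable equivalence relation with $s^{O(1)}$ classes among the strings of length at most $s$. A *$\star$-cross-composition* of $L$ into $\mathcal Q$ maps equivalent strings $x_1,\dots,x_t$ of length at most $s$, in deterministic polynomial time, to an instance $(y,k)$ whose answer is the $\star$ of the answers to the $x_i$.

It is *standard* if $k\le(s+\log t)^{O(1)}$. It has *exponent* $1/d$ if there is a constant $c$ such that $k=O(t^{1/d+\eta}s^c)$ for every $\eta>0$.

A standard cross-composition has exponent $1/d$ for every $d>0$.

**Theorem 1** ([10, Theorem 4]). *Let $0<\varepsilon<d$. If an NP-hard language $\star$-cross-composes into $\mathcal Q$ with exponent $1/d$, and $\mathcal Q$ has a deterministic compression of size $O(k^{d-\varepsilon})$, then NP = coNP.*

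### 2.2 Statistical Zero Knowledge

We treat the classical and quantum cases together, viewing distributions as diagonal density matrices. We write ZK for SZK in the first case and QSZK in the second. A *pair* $P=(P^0,P^1)$ consists of two circuits that prepare states of the same length. Its *distance* is $\Delta(P)=\frac12\|P^0-P^1\|_1$.

**Theorem 2** ([17, 18, 21]). *Distinguishing pairs with $\Delta(P)\ge2/3$ from pairs with $\Delta(P)\le1/3$ is complete for ZK. Moreover, from $P$ and $1^m$ one can compute in polynomial time pairs $P^+$ and $P^-$ such that:*

- *if $\Delta(P)\ge2/3$, then $\Delta(P^+)\ge1-2^{-m}$ and $\Delta(P^-)\le2^{-m}$;*
- *if $\Delta(P)\le1/3$, the same holds with $P^+$ and $P^-$ exchanged.*

Once $m$ is fixed, we call a pair *far* if its distance is at least $1-2^{-m}$, and *near* if it is at most $2^{-m}$. We use three standard polynomial-time operations [18, 21].

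1. The pair $\bigvee_iP_i=(\bigotimes_iP_i^0,\bigotimes_iP_i^1)$ has distance between $\max_i\Delta(P_i)$ and $\sum_i\Delta(P_i)$.
2. Side $c$ of the pair $\bigwedge_iP_i$ draws uniform bits $c_i$ with $\bigoplus_i c_i=c$ and outputs $\bigotimes_iP_i^{c_i}$. Its distance is $\prod_i\Delta(P_i)$.
3. Suppose an algorithm with coins $\omega$ constructs a pair $P_\omega$. *Revealing the coins* gives the pair whose side $c$ draws $\omega$ and outputs it together with $P_\omega^c$. Its distance is $\mathbb E_\omega\Delta(P_\omega)$.

**Lemma 1.** *From $P$, $1^r$, and $1^m$ one can compute pairs $\mathrm{High}_r(P)$ and $\mathrm{Low}_r(P)$ in polynomial time with the following property. If $\Delta(P)\ge1/r$, then the first is far and the second is near. If $\Delta(P)\le1/(12r^2)$, then the first is near and the second is far.*

*Proof.* Take the product of $4r^2$ copies of $P$. In the first case its distance is at least $1-2e^{-2}>2/3$, by Hoeffding's inequality applied to the outcomes of an optimal test on each copy. In the second case it is at most $1/3$. Apply Theorem 2. □

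Now let $T\mapsto\rho_T$ map $\{0,1\}^q$ to states of $\ell\ge1$ qubits. For nonempty $S\subseteq[q]$, let $P_S^c$ be the average of $\rho_T$ over all $T$ with $\bigoplus_{a\in S}T_a=c$.

**Lemma 2** (Ben-Aroya, Regev, and de Wolf [1]). *For every $D\ge1$ we have $\sum_{|S|=D}\Delta(P_S)^2\le4\ell^D$.*

Indeed, $\Delta(P_S)$ is the trace norm of the Fourier coefficient $\hat\rho(S)$. Lemma 6 of [1] states that $\sum_S\delta^{|S|}\|\hat\rho(S)\|_1^2\le2^{2\delta\ell}$ for $0\le\delta\le1$, and we take $\delta=1/\ell$.

### 2.3 Collisions and List Decoding

TFNP is the class of NP search problems in which every instance has a solution. The problem COLLISION asks, given a circuit with more inputs than outputs, for two distinct inputs with the same output. PWPP is the subclass of TFNP that many-one reduces to COLLISION [16].

**Lemma 3** (cf. [16]). *Solving every instance in a given list of COLLISION instances many-one reduces to COLLISION.*

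*Proof.* Pad the $i$-th circuit $C_i$ so that it has $\ell_i+1$ inputs and $\ell_i$ outputs, and let $M=1+\sum_i\ell_i$. Define $C_i^*$ on $M$ bits by starting with the first $\ell_i$ bits and absorbing the others one at a time through $C_i$. Tracing a collision of $C_i^*$ backwards gives a collision of $C_i$. The circuit $x\mapsto(C_i^*(x))_i$ has $M-1$ outputs, and any collision for it is a collision for every $C_i^*$. □

**Lemma 4** (Guruswami and Sudan [13]). *Given $M$ distinct points of $\mathbb F^2$ and a degree bound $m$, one can list all polynomials of degree at most $m$ that pass through more than $\sqrt{mM}$ of the points, in deterministic time polynomial in $M$, $m$, and $|\mathbb F|$.*

## 3 Cross-composition under weaker hypotheses

Our main result is the following.

**Theorem 3.** *Let $0<\varepsilon<d$. Suppose that an NP-hard language AND- or OR-cross-composes into $\mathcal Q$ with exponent $1/d$, and that $\mathcal Q$ has a compression of size $O(k^{d-\varepsilon})$.*

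1. *If the compression is deterministic, then NP = coNP and TFNP = PWPP.*
2. *If it is deterministic or randomized, then PH = SZK.*
3. *If it is quantum, then NP ⊆ QSZK.*

*In particular, these conclusions hold for a standard cross-composition and a compression of any polynomial size.*

### 3.1 Distillations and Table Lookups

**Definition 3** (distillation). Let $t(s)\geq 1$ be polynomially bounded and computable in time $s^{O(1)}$. A *$\star$-distillation* for $L$ is a polynomial-time algorithm that maps $1^s$ and $t(s)$ strings of length at most $s$ to at most $t(s)\,s^{o(1)}$ bits or qubits. A decoder depending only on $s$ must recover the $\star$ of their answers with error at most $1/3$, and without error in the deterministic case.

The next lemma follows the argument of [3, Theorem 6].

**Lemma 5.** *Under the assumptions of Theorem 3, the NP-hard language has a $\star$-distillation of the same type (deterministic, randomized, or quantum) as the compression.*

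*Proof.* Sort $t$ given strings into their $R=s^{O(1)}$ equivalence classes. Compose and compress each class separately. With $\eta=\varepsilon/(2d^2)$ and $\delta=\varepsilon/(2d)$, each output has length
$$O\big((t^{1/d+\eta}s^c)^{d-\varepsilon}\big)=O(t^{1-\delta}s^{cd}).$$
If the compression can err, repeat it $O(\log (R+1))$ times per class, so that a majority vote errs with probability at most $1/(3R)$. Pad all outputs to a common length and concatenate them. The decoder takes the $\star$ of the answers for the classes.

The total length is $s^{O(1)}t^{1-\delta}$, with an exponent of $s$ that does not depend on $t$. This is $O(t)$ when $t$ is a sufficiently large fixed power of $s$. □

**Definition 4** (pointer). A *pointer of width $b$* is a Boolean circuit with outputs in $\{0,1\}^b\cup\{\bot\}$. It *points to* $a$ if its set of outputs other than $\bot$ is exactly $\{a\}$.

**Lemma 6** (lookup lemma). *Suppose that an NP-hard language $L$ has a $\star$-distillation. Then there are an efficiently computable $b=b(n)=O(\log n)$ and a polynomial-time algorithm $K$ of the same type, such that the following holds for large $n$ and $q=2^b$.*

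*The input to $K$ is $1^n$, a pointer $C$ of width $b$ and encoding length at most $n$, and a table $T\in\{0,1\}^q$. Its output has length exactly $\ell=\lfloor q/n^3\rfloor\ge1$. If $C$ points to $a$, then a decoder depending only on $n$ recovers $T_a$ from the output, with the error of the distillation.*

*Proof.* Let $S$ denote an explicit list of addresses. Both of the following languages are in NP:
$$L_{\rm OR}=\{(C,S): C\text{ has an output in }S\},$$
$$L_{\rm AND}=\{(C,S): C\text{ has an output outside }S\cup\{\bot\}\}.$$
Fix a reduction from $L_\star$ to $L$. For some constant $c$, it maps strings of length at most $n^5$ to strings of length at most $s=n^c$. Put $t=t(s)$, and let $q=2^b$ be the largest power of two not exceeding $n^4t$. Split the $q$ addresses into $t$ possibly empty blocks of size at most $n^4$.

For OR, let $S_i$ consist of the addresses in block $i$ at which $T$ is $1$. For AND, take those at which $T$ is $0$. If $C$ points to $a$, then in both cases the $\star$ of the answers to $(C,S_1),\dots,(C,S_t)$ equals $T_a$.

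Each $(C,S_i)$ has length $O(n^4\log n)\le n^5$. The algorithm $K$ reduces these instances to $L$ and distills them. The result has length $t\,n^{o(1)}$, whereas $q/n^3>tn/2$. So it can be padded to length $\ell$. □

### 3.2 The Collapse to Zero Knowledge

We state the decoding step abstractly, because Section 4 uses it again. Below, $\varphi$ is a 3-CNF formula of length $m$ with $\nu\le m$ variables, and assignments are vectors in $\mathbb F_2^\nu$.

**Lemma 7.** *Let $b=O(\log m)$ and $r\le m^{O(1)}$ be efficiently computable positive integer functions of $m$. Suppose that a polynomial-time algorithm, given $\varphi$, a matrix $A\in\mathbb F_2^{b\times\nu}$, and $a\in\mathbb F_2^b$, outputs a pair $P(A,a)$ with the following properties for large $m$.*

> **"Hit":** *If $w$ is the only satisfying assignment of $\varphi$, then $\Delta(P(A,Aw))\ge1/r$.*
>
> **"Sparse":** *The average of $\Delta(P(A,a))$ over $a$ is $o(1/(mr^4))$, uniformly in $\varphi$ and $A$.*

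*Then NP ⊆ ZK. In the classical case, PH = SZK.*

*Proof.* Choose $A\in\mathbb F_2^{b\times\nu}$ and $v_1,\dots,v_\nu\in\mathbb F_2^b$ uniformly and independently. Let $A_j$ be $A$ with $v_j$ added to its $j$-th column, and put $r'=12r^2$. For $u\in\mathbb F_2^b$ and $j\in[\nu]$, attach pairs to the two literals of the $j$-th variable $x_j$:
$$X_u(x_j)=\mathrm{High}_r\big(P(A_j,u+v_j)\big),\qquad X_u(\neg x_j)=\mathrm{Low}_{r'}\big(P(A_j,u+v_j)\big).$$
*At least one of these two pairs is always near.* By Lemma 1, the first is near if $\Delta(P(A_j,u+v_j))\le1/r'$, and the second is near otherwise. Define
$$Z=\bigvee_{u\in\mathbb F_2^b}\ \ \bigwedge_{\text{clauses }\Gamma\text{ of }\varphi}\ \ \bigvee_{\lambda\in\Gamma}X_u(\lambda).$$
This pair can be built in polynomial time, as $2^b=m^{O(1)}$.

**Soundness.** Suppose that $\varphi$ is unsatisfiable, and fix $u$. By the observation above, there is an assignment under which every false literal has a near pair. This assignment falsifies some clause, whose pair then has distance at most $3\cdot2^{-m}$. Thus, for every outcome of the coins,
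$$\Delta(Z)\le 3\cdot2^{b-m}\le2^{-m/2}.$$

**Completeness.** Suppose that $w$ is the only satisfying assignment, and consider $u=Aw$. We have $A_jw=u+w_jv_j$.

If $w_j=1$, then $u+v_j=A_jw$. So $X_u(x_j)$ is far by "Hit".

If $w_j=0$, then $u+v_j=A_jw+v_j$. Since $A$ is uniform, $A_j$ is independent of $v_j$. Hence, conditioned on $A_j$, this address is uniform. By "Sparse" and Markov's inequality,
$$\Delta(P(A_j,u+v_j))\le\frac1{1728r^4}=\frac1{12r'^2}$$
except with probability $o(1/m)$. When this inequality holds, $X_u(\neg x_j)$ is far.

Therefore, with probability at least $1/2$, every literal that is true under $w$ has a far pair. Then $\Delta(Z)\ge(1-2^{-m})^m\ge1/2$.

**General formulas.** Valiant and Vazirani [20] give a randomized polynomial-time map from a 3-CNF formula $\psi$ of length $N$ to a 3-CNF formula $\varphi$, which we may take to have length at least $N$. If $\psi$ is unsatisfiable, so is $\varphi$. Otherwise $\varphi$ is uniquely satisfiable with probability $\Omega(1/N)$.

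Apply this map, build $Z$, and reveal all coins. The resulting pair has distance $\Omega(1/N)$ if $\psi$ is satisfiable, and at most $2^{-N/2}$ otherwise. Applying $\mathrm{High}_{N^2}$ gives, for large $N$, a deterministic reduction from 3-SAT to the complete problem of Theorem 2. Hence NP ⊆ ZK.

In the classical case, SZK ⊆ AM ∩ coAM (see [18]) now gives coNP ⊆ AM, so PH = AM [4]. A language in AM has a randomized reduction to 3-SAT with error at most $1/10$. Compose it with the reduction above, polarized to error $1/10$, and reveal the coins. The distance is at least $0.81$ on YES-instances and at most $0.2$ on NO-instances. Thus AM ⊆ SZK, and PH = SZK. □

**Theorem 4.** *If an NP-hard language has a deterministic or randomized $\star$-distillation, then PH = SZK. If it has a quantum one, then NP ⊆ QSZK.*

*Proof.* Use Lemma 6 with $n=m^2$. Given $\varphi$ and $A$, let $C$ be the pointer that outputs $Aw$ if $w$ satisfies $\varphi$, and $\bot$ otherwise. Its encoding length is $O(m\log^2m)\le n$.

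Let $\rho_T$ be the output of $K$ on $C$ and $T$. Side $c$ of $P(A,a)$ draws a uniform table with $T_a=c$ and outputs $\rho_T$.

If $w$ is the only satisfying assignment, then $C$ points to $Aw$. The decoder distinguishes the two sides of $P(A,Aw)$, which gives "Hit" with $r=3$.

For arbitrary $\varphi$ and $A$, Lemma 2 with $D=1$ and the Cauchy–Schwarz inequality give
$$\mathbb E_a\,\Delta(P(A,a))\le2\sqrt{\ell/q}\le2m^{-3}.$$
This is "Sparse", so Lemma 7 applies. □

Together with Lemma 5, this proves parts 2 and 3 of Theorem 3.

### 3.3 The Collapse to Collision Finding

A collision solver may choose its answer adversarially after seeing the whole instance. We therefore replace the random hashing of Section 3.2 by a code that can be decoded in the worst case.

**Lemma 8.** *Suppose that an NP-hard language has a deterministic $\star$-distillation. Then any pointer $F$, of arbitrary width, can be mapped in polynomial time to an instance of COLLISION with the following property. From any solution one can compute in polynomial time a list of strings that contains $z$ whenever $F$ points to $z$.*

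*Proof.* Let $F$ have width $\nu$ and encoding length $m\ge\nu$. By padding, assume that $m$ is large. Use Lemma 6 with $n=m^2$. Let $\mathbb F$ be the smallest field of characteristic two with $|\mathbb F|>4mq^2$; its size is polynomial in $m$.

For $z\in\{0,1\}^\nu$, put $p_z(X)=\sum_iz_iX^{i-1}$. For $\alpha,\beta\in\mathbb F$, let $g_{\alpha,\beta}(y)$ be the first $b$ coordinates of $\alpha y+\beta$ over $\mathbb F_2$. These maps form a pairwise independent family.

For each triple $(\xi,\alpha,\beta)\in\mathbb F^3$, define a pointer $C_{\xi,\alpha,\beta}$. It runs $F$, passes on the output $\bot$, and replaces any other output $z$ by $g_{\alpha,\beta}(p_z(\xi))$. This replacement is affine over $\mathbb F_2$, so the new pointer has encoding length $O(m\log^2m)\le n$.

Each map $T\mapsto K(1^n,C_{\xi,\alpha,\beta},T)$ takes $q$ bits to fewer than $q$ bits, and so is an instance of COLLISION. Merge all these instances by Lemma 3.

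A solution gives, for every triple, two distinct tables with the same output. Let $a(\xi,\alpha,\beta)$ be an address at which they differ. The pointer $C_{\xi,\alpha,\beta}$ does not point to this address, since otherwise the decoder would read two different bits from the same string. Hence, if $F$ points to $z$, then $p_z(\xi)$ lies in
$$S_\xi=\{y\in\mathbb F:\ g_{\alpha,\beta}(y)\ne a(\xi,\alpha,\beta)\text{ for all }\alpha,\beta\}.$$

We claim that $|S_\xi|\le q^2$. For random $\alpha,\beta$ and a fixed address $a$, the number of $y\in S_\xi$ with $g_{\alpha,\beta}(y)=a$ has mean $|S_\xi|/q$ and variance at most $|S_\xi|/q$. By Chebyshev's inequality it is zero with probability at most $q/|S_\xi|$. If $|S_\xi|>q^2$, a union bound gives some $g_{\alpha,\beta}$ that maps $S_\xi$ onto all $q$ addresses. This contradicts the definition of $S_\xi$.

There are thus $M\le|\mathbb F|q^2$ points $(\xi,y)$ with $y\in S_\xi$, and we can compute them all. The polynomial $p_z$ passes through $|\mathbb F|>2\sqrt{mM}$ of them. Lemma 4 yields a list containing $p_z$, and hence $z$. □

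**Theorem 5.** *If NP = coNP and an NP-hard language has a deterministic $\star$-distillation, then TFNP = PWPP.*

*Proof.* Take a problem in TFNP, with the solutions for each instance $x$ padded to a common length. The statement "$z$ is the lexicographically first solution for $x$" is in coNP, and therefore has an NP verifier.

Given $x$, build the pointer $F$ that reads $z$ and a certificate, outputs $z$ if this verifier accepts, and outputs $\bot$ otherwise. It points to the first solution. By Lemma 8, a single collision gives a list containing that solution. We test the members of the list and return one that is a solution. □

Part 1 of Theorem 3 now follows from Theorem 1, Lemma 5, and Theorem 5.

### 3.4 Relativized Limits

If P = NP, then every parameterized problem in NP has a trivial kernel. So the best possible form of Theorem 3 would conclude P = NP. The second part of the next theorem refutes this form relative to an oracle. The first part shows that, relative to an oracle, our hypothesis is strictly weaker than NP ≠ coNP.

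Let $\mathrm{SAT}^O$ be satisfiability for circuits with oracle gates, which is complete for $\mathrm{NP}^O$. We use an encoding in which a circuit of length $s$ makes only queries shorter than $s$.

**Theorem 6.**

1. *Relative to some oracle, NP = coNP and TFNP ≠ PWPP.*
2. *Relative to some oracle $O$, both the AND and the OR of any list of $\mathrm{SAT}^O$ instances of maximum length $s$ compress deterministically to $s+1$ bits, with target language in $\mathrm{NP}^O$. Nevertheless, $\mathrm{NP}^O\not\subseteq\mathrm{BPP}^O$.*

*Proof.* (1) For each circuit $C$, choose an independent uniform secret $u_C\in\{0,1\}^{|C|}$. Let $O$ consist of the triples $\langle C,c,u_C\rangle$ in which the bit $c$ says whether $C\in\mathrm{SAT}^O$. This is well defined by induction on length, and it gives $\mathrm{NP}^O=\mathrm{coNP}^O$. Finding the triple for a given $C$ is a problem in $\mathrm{TFNP}^O$.

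Consider a purported reduction from this problem to COLLISION, and an input $C$ of length $n$. Fix the secrets of all shorter circuits, and let $O'$ contain only their triples. Using $O'$, run the reduction, take the first collision of the resulting circuit, and map it back to a solution.

The two parts of the reduction and the two evaluations of the collision make $n^{O(1)}$ queries. These queries and the output are independent of the remaining secrets. So, with probability $1-o(1)$, none of them names a circuit of length at least $n$ together with its secret. In that case the same computation is valid relative to $O$, and its output is wrong. Each of the countably many reductions is therefore correct with probability zero.

(2) A *task* $Y$ of level $s$ is a connective together with a list of circuits of maximum length $s$. Let $\mathrm{val}(Y)$ be its answer. For each $s$, choose independent uniformly random functions
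$$h_s:\{\text{tasks of level }s\}\to\{0,1\}^s,\qquad g_s:\{0,1\}^s\to\{0,1\},\qquad u_s:\{0,1\}^s\to\{0,1\}^s.$$
The oracle has two kinds of queries at level $s$, both of length at least $s$:

- a task $Y$ is answered, bit by bit, with $(h_s(Y),\ \mathrm{val}(Y)\oplus g_s(h_s(Y)))$;
- a *guess* $(z,c,u)$ with $|z|=s$ is accepted exactly if $(c,u)=(g_s(z),u_s(z))$.

The value of a task depends only on lower levels, so $O$ is well defined. The first kind of query is the desired compression. Its target $\{(z,c):c\ne g_{|z|}(z)\}$ is in $\mathrm{NP}^O$.

If $\mathrm{NP}^O\subseteq\mathrm{BPP}^O$, then prefix search lets a probabilistic polynomial-time machine, on input $1^n$, make an accepted guess at level $n$ with probability at least $2/3$. Consider any machine making at most $p=n^{O(1)}$ queries. We may assume that it receives whole answers and never repeats a query. Fix its coins and all levels below $n$.

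Call a transcript *quiet* if, at every level $s\ge n$, all guesses are rejected and the returned values of $h_s$ are distinct. In an *ideal* run, all tasks at these levels receive independent uniform answers and all guesses at these levels are rejected. An ideal run is quiet with probability at least $1-p^22^{-n}$.

Fix a quiet transcript, and expose the real levels in increasing order. At level $s$ the values $\mathrm{val}(Y)$ are already determined. Since the hash values in the transcript are distinct, its task answers have the same probability as in the ideal run. Independently, $u_s$ avoids all $p_s$ guesses at this level with probability at least $1-p_s2^{-s}$. So the real probability of the transcript is at least $1-p2^{-n}$ times its ideal probability.

Summing over quiet transcripts, a real run is quiet with probability $1-o(1)$. By Markov's inequality, each machine succeeds for all $n$ only on a set of oracles of measure zero. There are countably many machines. □

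## 4 Lower bounds for small advantage

By Theorem 3, all kernel lower bounds of [3] hold unless both TFNP = PWPP and PH = SZK. We now ask how small the advantage of a compression may be before such bounds fail.

### 4.1 Threshold Kernels

A *polynomial threshold kernel* outputs, in polynomial time, strings $y_1,\dots,y_M$ of length $k^{O(1)}$ and a number $\tau\in\{0,\dots,M+1\}$. The input is a YES-instance exactly if at least $\tau$ of the strings lie in a fixed, arbitrary language. Disjunctive, conjunctive, and majority Turing kernels are special cases.

A threshold kernel gives a polynomial compression with advantage $\Omega(1/M)$. To see this, add $M+1-\tau$ dummy YES-strings and $\tau$ dummy NO-strings. A strict majority of the $2M+1$ strings then has the right answer, and we output one at random.

CLIQUE parameterized by vertex cover has both a cross-composition and a disjunctive kernel [3, Section 4.2]. So cross-composition alone cannot exclude inverse-polynomial advantage. We show that WK[1]-hardness can.

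The class WK[1] consists of the problems with a polynomial parameter transformation to $k$-CLIQUE on $n$-vertex graphs, parameterized by $k\log n$ [15]. Hardness refers to the same transformations. Examples of WK[1]-hard problems are CONNECTED VERTEX COVER by solution size, SET COVER by universe size, and CNF-SAT by number of variables [15].

**Theorem 7.** *Suppose that a WK[1]-hard problem has a compression of size $k^{O(1)}$ with advantage at least $(|x|+k)^{-O(1)}$. If the compression is randomized, then PH = SZK. If it is quantum, then NP ⊆ QSZK. In particular, no WK[1]-hard problem has a polynomial threshold kernel unless PH = SZK.*

*Proof.* We use the following problem.

> XOR LOOKUP
> **Instance:** A 3-CNF formula $\varphi$ on $\nu$ variables, matrices $A^{(1)},\dots,A^{(D)}\in\mathbb F_2^{b_0\times\nu}$, and tables $T_1,\dots,T_D$ of $2^{b_0}$ bits each.
> **Parameter:** $k=|\varphi|+Db_0$.
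> **Question:** Is there a satisfying assignment $w$ with $\bigoplus_iT_i[A^{(i)}w]=1$?

This problem is in WK[1]. The condition on $w$ is computed by a circuit with $k^{O(1)}$ gates, if each table access counts as one gate with $b_0$ inputs. For each gate, create one vertex for every consistent assignment to its input and output wires, requiring the output of the circuit to be $1$. Join vertices of different gates when they agree on shared wires. Cliques with one vertex per gate correspond to accepted assignments. The graph has polynomial size, and the logarithm of its order is $k^{O(1)}$.

Hence, for some integer $c\ge1$, XOR LOOKUP has a compression of size $k^c$ with advantage $N^{-c}$ on instances of length $N$. The constant $c$ does not depend on $D$, which is part of the input.

We verify the conditions of Lemma 7. Let $D=32c+4$. For formulas of length $m$, let $q_0=2^{b_0}$ be the least power of two that is at least $(2m)^{2c}$, and put $b=Db_0$. Split a matrix $A\in\mathbb F_2^{b\times\nu}$ into $D$ blocks $A^{(i)}$ of rows, and an address $a\in\mathbb F_2^b$ into parts $a_1,\dots,a_D$.

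For large $m$, the instance formed by $\varphi$, these matrices, and any tables $T=(T_1,\dots,T_D)$ has $k\le2m$ and $N\le q_0^2$. Let $\rho_T$ be its compression, padded to a fixed length $\ell\le2\sqrt{q_0}$. The two sides of $P(A,a)$ output $\rho_T$ for uniform tables conditioned on $\bigoplus_iT_i[a_i]$ being $0$ and $1$, respectively.

If $w$ is the only satisfying assignment and $a=Aw$, this parity is the answer to the instance. So "Hit" holds with $r=q_0^{2c}$.

The $q_0^D$ addresses specify distinct sets of $D$ table positions. By Lemma 2 and Cauchy–Schwarz,
$$\mathbb E_a\,\Delta(P(A,a))\le2(\ell/q_0)^{D/2}=O(q_0^{-D/4})=O\big(1/(q_0r^4)\big).$$
As $q_0\ge m^2$, this gives "Sparse". □

### 4.2 Problems Parameterized by Vertex Cover

The other three problems that [3] parameterizes by vertex cover behave differently from CLIQUE. The reductions below reuse the selector gadgets of that paper.

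**Corollary 1.** *Consider CHROMATIC NUMBER, WEIGHTED FEEDBACK VERTEX SET, and WEIGHTED ODD CYCLE TRANSVERSAL, parameterized by the size of a given vertex cover. Unless PH = SZK, none of them has a polynomial threshold kernel, or a randomized polynomial compression with inverse-polynomial advantage.*

*Proof.* By Theorem 7 it suffices to prove WK[1]-hardness.

For CHROMATIC NUMBER, start with a CNF formula on $n$ variables and no tautological clauses. Take a clique $z,p_1,\dots,p_n$. For variable $i$, add two adjacent literal vertices, joined to the whole clique except $z$ and $p_i$. For each clause, add a vertex joined to $z$, to its literals, and to every $p_i$ whose variable it does not contain.

With $n+1$ colors, exactly one literal of each variable gets the color of $z$; call it true. A clause vertex can be colored exactly if one of its literals is true. So the graph is $(n+1)$-colorable if and only if the formula is satisfiable. The $3n+1$ vertices other than the clause vertices form a vertex cover.

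For the weighted problems, start with a $k$-CLIQUE instance $G$ whose vertices have distinct labels of $\lambda=\lceil\log n\rceil$ bits. The gadget is a $K_4$ on $a,b,c,d$, with an extra degree-two vertex completing each of $ab,bc,cd,da$ to a triangle. Meeting all its triangles takes at least two vertices. The only two-vertex choices are $\{a,c\}$ and $\{b,d\}$, and each leaves a forest. We let this choice encode a bit, and use $k\lambda$ gadgets to encode $k$ labels.

For each $1\le i<j\le k$ and each ordered pair $(u,v)$ of adjacent vertices of $G$, add a vertex of weight one. Join it to the gadget pairs whose deletion encodes that label $i$ is $u$ and label $j$ is $v$. Let $M$ be the number of added vertices. Give all gadget vertices weight $M+1$, and set the budget to
$$2k\lambda(M+1)+M-\tbinom k2.$$

A solution within budget deletes exactly one encoding pair from each gadget. An added vertex is isolated by these deletions if it matches the encoded labels, and otherwise it lies in a surviving triangle. At most one added vertex matches for each $i<j$. So, for both problems, the budget can be met exactly if some $k$ labels describe a clique. The $8k\lambda$ gadget vertices form a vertex cover. □

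## 5 Conclusions

A polynomial kernel for a problem into which an NP-hard language cross-composes does more than equate NP with coNP. It collapses TFNP to PWPP and the polynomial hierarchy to SZK. The zero-knowledge consequence needs no advice, tolerates two-sided error, and has a quantum analogue.

Whether P ≠ NP alone implies these lower bounds remains open, and by Theorem 6 a proof cannot relativize. Theorem 7 also leaves open whether WK[1]-hard problems can have unrestricted adaptive polynomial Turing kernels.

## References

[1] A. Ben-Aroya, O. Regev, R. de Wolf. A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs. FOCS 2008. arXiv:0705.3806.

[2] H. L. Bodlaender, R. G. Downey, M. R. Fellows, D. Hermelin. On problems without polynomial kernels. *J. Comput. Syst. Sci.*, 2009.

[3] H. L. Bodlaender, B. M. P. Jansen, S. Kratsch. Kernelization lower bounds by cross-composition. arXiv:1206.5941, 2012.

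[4] R. Boppana, J. Håstad, S. Zachos. Does co-NP have short interactive proofs? *Inf. Process. Lett.*, 1987.

[5] E. Burjons, P. Rossmanith. Lower bounds for conjunctive and disjunctive Turing kernels. IPEC 2021.

[6] Y. Chen, J. Flum, M. Müller. Lower bounds for kernelizations and other preprocessing procedures. *Theory Comput. Syst.*, 2011.

[7] H. Dell. AND-compression of NP-complete problems: Streamlined proof and minor observations. *Algorithmica*, 2016.

[8] H. Dell, D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. *J. ACM*, 2014.

[9] A. Drucker. New limits to classical and quantum instance compression. *SIAM J. Comput.*, 2015.

[10] F. V. Fomin, P. A. Golovach. Kernelization lower bounds under NP ≠ coNP. arXiv:2612.25558, 2026.

[11] L. Fortnow, R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. *J. Comput. Syst. Sci.*, 2011.

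[12] O. Goldreich, L. A. Levin. A hard-core predicate for all one-way functions. STOC 1989.

[13] V. Guruswami, M. Sudan. Improved decoding of Reed–Solomon and algebraic-geometry codes. *IEEE Trans. Inf. Theory*, 1999.

[14] D. Harnik, M. Naor. On the compressibility of NP instances and cryptographic applications. *SIAM J. Comput.*, 2010.

[15] D. Hermelin, S. Kratsch, K. Sołtys, M. Wahlström, X. Wu. A completeness theory for polynomial (Turing) kernelization. *Algorithmica*, 2015.

[16] E. Jeřábek. Integer factoring and modular square roots. *J. Comput. Syst. Sci.*, 2016.

[17] T. Okamoto. On relationships between statistical zero-knowledge proofs. *J. Comput. Syst. Sci.*, 2000.

[18] A. Sahai, S. Vadhan. A complete problem for statistical zero knowledge. *J. ACM*, 2003.

[19] D. Sivakumar. On membership comparable sets. *J. Comput. Syst. Sci.*, 1999.

[20] L. G. Valiant, V. V. Vazirani. NP is as easy as detecting unique solutions. *Theor. Comput. Sci.*, 1986.

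[21] J. Watrous. Quantum statistical zero-knowledge. arXiv:quant-ph/0202111, 2002.
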